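# No stepsize rule can replace momentum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smooth convex function on which gradient descent has error at least $c\,n^{-2+\delta}$ after $n$ steps, for every $n$ and **every** sequence of nonnegative stepsizes. Here $\delta>0$ is an absolute constant. For each large condition number $\kappa$, we also construct a function on which every such sequence needs $\Omega(\kappa^{1/2+\delta}\log(1/\varepsilon))$ steps. The function is fixed before the stepsizes are chosen. Hence no linesearch, adaptive rule or randomized rule gives gradient descent, or forward-backward splitting, Nesterov's rate, even with complete knowledge of the objective.

## 1. Introduction

Bello Cruz and Nghia [1] study the forward-backward iteration
$$x_{k+1}=\operatorname{prox}_{h_kg}\big(x_k-h_k\nabla f(x_k)\big)$$
with $h_k$ chosen by a linesearch. For Lipschitz gradients they obtain the rate $O(1/n)$, and $o(1/n)$ in finite dimensions. To reach the optimal rate $O(1/n^2)$ they add momentum, following [2, 3].

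Could a better stepsize rule achieve this without momentum? We show that it cannot, already for $g=0$, that is, for
$$x_{k+1}=x_k-h_k\nabla f(x_k),\qquad h_k\ge0. \tag{GD}$$
We call $f$ *$L$-smooth* if $\nabla f$ is $L$-Lipschitz.

### Previous results

*Quadratics.* Chebyshev stepsizes attain the rate $n^{-2}$ and the complexity $\sqrt\kappa\log(1/\varepsilon)$ (Young [4]). These orders are optimal among first-order methods (Nemirovski and Yudin [5]).

*Predetermined schedules.* Long steps also accelerate (GD) on general smooth convex functions [6, 7]. The silver schedule of Altschuler and Parrilo [6] has rate $n^{-\log_2(1+\sqrt2)}\approx n^{-1.2716}$, and it extends to forward-backward splitting [8]. Ma and Chen [9] proved that no predetermined schedule reaches $n^{-2}$. After improvements including [10, 11], Jeong and Hong [12] proved that the silver rate is sharp. These lower bounds build the hard function from the schedule, so they do not apply when the stepsizes depend on the function.

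*Adaptive and random stepsizes.* Particular rules, such as exact linesearch [13], are known not to accelerate. On the other hand, random stepsizes attain the fully accelerated asymptotic rate on separable functions [14]. To my knowledge, the best lower bounds valid for arbitrary stepsize rules were still the classical $n^{-2}$ and $\sqrt\kappa\log(1/\varepsilon)$. These do not distinguish (GD) from Nesterov's method.

### The result

**Theorem 1.** There are absolute constants $\delta,c,C,\kappa_0>0$ for which the following hold.

**(a)** For every $\kappa\ge\kappa_0$ there are a $1$-smooth, $(1/\kappa)$-strongly convex $f:\ell^2\to\mathbb R$ with minimizer $0$, and a point $x_0\neq0$, such that for all nonnegative sequences $(h_k)$ and all $n$,
$$\|x_n\|\ge\exp\!\big(-Cn/\kappa^{1/2+\delta}\big)\,\|x_0\|.$$

**(b)** There are a $1$-smooth convex $f:\ell^2\to\mathbb R$ with minimizer $0$, and a point $x_0\ne0$, such that for all nonnegative sequences $(h_k)$ and all $n\ge1$,
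$$f(x_n)-\min f\ge \frac{c\,\|x_0\|^2}{n^{2-\delta}},\qquad \|\nabla f(x_n)\|\ge\frac{c\,\|x_0\|}{n^{2-\delta}}.$$

**(c)** For every $N\ge1$, statement (a) holds for all $n\le N$ on some $\mathbb R^d$, with an extra factor $1/2$. There is also a $1$-smooth convex function on some $\mathbb R^d$, with minimizer $0$, and a point $x_0\neq 0$, such that $f(x_n)-\min f\ge c\|x_0\|^2N^{-2+\delta}$ for all nonnegative $(h_k)$ and all $n\le N$.

Every stepsize rule produces some sequence $(h_k)$. The theorem therefore covers all of them, including nonmonotone linesearches with unlimited free trial evaluations. For randomized rules it holds for every outcome.

The result is a qualitative separation: the $\delta$ given by the proof is extremely small. I do not determine the optimal exponent for adaptive stepsizes, which now lies in $[\log_2(1+\sqrt2),\,2-\delta]$. Negative stepsizes and asymptotic rates in a fixed dimension are not treated.

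### The idea

On the function $x^2/2$, a step $h$ multiplies $x^2$ by $(1-h)^2$. The exponent $1/2$ in $\sqrt\kappa$ comes from the exact cancellation
$$\int_0^\infty\log|1-h|\;h^{-3/2}\,dh=0 .$$
We break this cancellation with a function that behaves like $\|x\|^2/2$, except that steps near $h=1$ are less effective.

**Proposition 2.** There is an absolute constant $B$ such that, for all sufficiently small $\theta>0$, the following exist:

- a separable Hilbert space $H$ and a unit vector $x_0\in H$;
- constants $0<\mu<\Lambda$;
- a random function $f_T:H\to\mathbb R$ that is always $\Lambda$-smooth and $\mu$-strongly convex, with $f_T(0)=0$ and $\nabla f_T(0)=0$.

For every fixed $h_0,\dots,h_{n-1}\ge0$, the iterates of (GD) on $f_T$ satisfy
$$\mathbb E\|x_n\|^2\ge\exp\sum_{k<n}\ell(h_k),$$
where
$$\ell(h)=2\log|1-h|+\mathbf 1_{\{|1-h|\le\theta/10\}}-B\theta^2\min(h,1).$$

After integration, the second term of $\ell$ gains order $\theta$, while the third loses only order $\theta^2$. A direct integral over $T$ and over curvatures then turns the expectation into a squared norm for one deterministic function.

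To prove the proposition, we tilt the gradient by an angle of about $\theta$ into a nearly unused direction. Section 2 prescribes these gradients along all stepsize sequences at once. Section 3 shows that they are consistent with a single convex function. Section 4 deduces Theorem 1.

Three ingredients are borrowed. Fresh orthogonal directions go back to [5]. Averaging $\log|1-\lambda h|$ over curvatures $\lambda$ is classical potential theory; see [14], which also discusses distributions over objectives. The extension by conjugation in Section 3.4 is the argument of Taylor, Hendrickx and Glineur [15].

## 2. Prescribing the dynamics

We use two small parameters. First $\Gamma$ is fixed as a sufficiently small absolute constant. Then $\theta$ is taken sufficiently small in terms of $\Gamma$. In Sections 2 and 3, the positive constants $c,C,A,B$ depend on neither.

### 2.1 Model functions

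Fix $\varphi\in C_c^\infty((0,1))$ with $\varphi\ge0$ and $\|\varphi\|_2=1$. For $\rho\in\mathbb R$ put
$$e(\rho)=\Gamma^{-1/2}\varphi\big((\,\cdot-\rho)/\Gamma\big)\in L^2(\mathbb R).$$
This is a nonnegative unit vector supported in $[\rho,\rho+\Gamma]$. Its integral is $\|\varphi\|_1\sqrt\Gamma$, and $\|e'(\rho)\|=\|\varphi'\|_2/\Gamma$. If $|\rho-\sigma|\ge\Gamma$, then both $e(\rho)$ and $e'(\rho)$ are orthogonal to $e(\sigma)$.

Let $H=\bigoplus_{j\ge0}E_j$ with $E_j=L^2(\mathbb R)$, and let $e_j(\rho)$ be the copy of $e(\rho)$ in $E_j$. Write $E_{<j}=\bigoplus_{i<j}E_i$. For $x\ne0$ we always write
$$r=\|x\|,\qquad\rho=\log r,\qquad\omega=x/r.$$
For $j\ge1$ define
$$\psi_j(x)=r\langle e_j(\rho),x\rangle,\qquad f_j(x)=\tfrac12\|x\|^2+\theta\psi_j(x),$$
with $\psi_j(0)=0$. Then
$$\nabla\psi_j(x)=r\,e_j(\rho)+bx,\qquad b=\langle e_j(\rho)+e_j'(\rho),\omega\rangle. \tag{1}$$
Differentiating again gives $\|\nabla^2\psi_j\|\le C\Gamma^{-2}$ away from $0$, and $\nabla\psi_j(0)=0$. For small $\theta$, therefore, $\theta\nabla\psi_j$ is $\frac1{100}$-Lipschitz and $|\theta b|\le\frac1{100}$.

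### 2.2 States and steps

Let $T=(T_{j,z})_{j\ge1,\,z\in\mathbb Z}$ be independent thresholds, uniform on $[\frac14,\frac12]$. Put $T_j(\sigma)=T_{j,\lfloor\sigma\rfloor}$.

We define a process on pairs $(x,j)$, where $j$ is called the *level*. It starts at $(x_0,1)$ with $x_0=-e_0(0)$. A step of size $h\ge0$ from $(x,j)$ produces
$$x^+=x-h\nabla f_j(x)=r\big(a\omega-\theta h\,e_j(\rho)\big),\qquad a=1-h(1+\theta b).$$
Put
$$m=\|x^+\|/r,\qquad \alpha=a/m,\qquad s=\theta h/m,\qquad\eta=-\langle e_j(\rho),\omega\rangle.$$
Then
$$\omega^+=\alpha\omega-s\,e_j(\rho),\qquad m^2=a^2+\theta^2h^2+2a\theta h\eta. \tag{2}$$

If $a\le0$, the step is a **flip**, and the next pair is $(x^+,j+1)$. If $a>0$, compute
$$D=\sup_{|\sigma-\rho|<\Gamma}\big(-\langle e_j(\sigma),\omega^+\rangle-T_j(\sigma)\big).$$

- If $D<0$, the step is a **stay**, and the next pair is $(x^+,j)$.
- If $D>\theta$, the step is a **jump**, and the next pair is $(x^+,j+1)$.
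- If $0\le D\le\theta$, the process is **killed**.

For fixed $T$, a **state** is a pair reachable by some finite stepsize sequence without being killed. By induction, a state of level $j$ lies in $E_{<j}\oplus E_j$ and has a nonzero component in $E_{<j}$. In particular $x^+\ne0$, so the definitions make sense.

By (2), the direction of a level-$j$ state has the form
$$\omega=\xi u-\sum_l w_l\,e_j(\rho_l),\qquad w_l=s_l\prod_{k>l}\alpha_k\ge0,\qquad 0<\xi\le1. \tag{3}$$
Here $u\in E_{<j}$ is the *entry direction*, that is, the value of $\omega$ on entering level $j$. The indices $l,k$ run over the stays made so far in that level, and $\rho_l$ is the log-radius before step $l$. In particular $\eta\ge0$.

**Lemma 3.** For a stay, the *drop* $\Delta=-\log m$ satisfies $\Delta\ge0$ and $s\ge\theta\Delta/2$. Every state $(x,j)$ satisfies
$$0\le\eta\le6\theta\Gamma,\qquad |b|\le A\theta,\qquad|\langle e_j(\sigma),\omega\rangle|\le12\theta\Gamma\quad\text{for }\sigma\le\rho+\Gamma, \tag{4}$$
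$$-\langle e_j(\sigma),\omega\rangle\le T_j(\sigma)\quad\text{for all }\sigma, \tag{5}$$
where $A=6(1+\|\varphi'\|_2)$. Every step from a state satisfies
$$m^2\ge a^2+(1-13\Gamma)\theta^2h^2. \tag{6}$$
In particular $|\alpha|\le1$ and $s\le2$.

*Proof.* For a stay, (2) and $\eta\ge0$ give $a\le m\le a+\theta h\le1-h/2$. Hence $0<\alpha\le1$ and
$$\frac h2\le\Delta\le\frac{1-m}m\le\frac{1-a}{m}\le\frac{2s}\theta .$$
If $\Delta\le1$, then $m\ge1/3$, and so $s\le6\theta\Delta$.

It follows that $\rho_l\ge\rho$ and $w_l\le s_l$ in (3). Let $0<\tau\le1$. The stays with $\rho_l<\rho+\tau$ have drops summing to less than $\tau$. Therefore
$$\sum_{\rho_l<\rho+\tau}w_l\le6\theta\tau.$$
Taking $\tau=\Gamma$ and $\tau=2\Gamma$, and using the supports of $e$ and $e'$, gives (4).

The left side of (5) vanishes on entering a level. After a stay, (5) holds for $|\sigma-\rho|<\Gamma$ because $D<0$. For other $\sigma$, its left side has only been multiplied by $\alpha\in(0,1]$.

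Finally, (6) is immediate from (2) when $a\ge0$. When $a<0$, use $|a|\le1.01h$ and $\eta\le6\theta\Gamma$. ∎

### 2.3 Growth along a fixed schedule

**Lemma 4.** Let $B=36A^2$. For fixed $h_0,\dots,h_{n-1}\ge0$, the process satisfies
$$\mathbb E\big[\|x_n\|^2\,\mathbf 1_{\text{not killed}}\big]\ge\exp\sum_{k<n}\ell(h_k).$$

*Proof.* Call a step *critical* if $a>0$ and $s\ge1/5$. If $a>0$ and $s<1/5$, then (4) gives $D\le12\theta\Gamma+\frac15-\frac14<0$. So only critical steps need to consult the thresholds.

A critical step has $0<a\le m\le5\theta h$. Together with $|\theta b|\le A\theta^2$, this gives $|1-h|\le6\theta$ and $m\le6\theta$. In particular it lowers $\rho$ by more than $3$.

Reveal thresholds only when they are consulted. A critical step consults the at most two variables $T_{j,z}$ for which $[z,z+1)$ meets $(\rho-\Gamma,\rho+\Gamma)$. Within a level, $\rho$ never increases, and each critical step lowers it by more than $3$. Thus these variables have not been revealed before.

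Given the past, $D$ is therefore the maximum of at most two variables, each uniform on an interval of length $1/4$. The conditional probability of being killed is at most $8\theta$. Hence
$$\mathbb P(\text{not killed})\ge\prod_{k<n}\big(1-8\theta\,\mathbf 1_{\{|1-h_k|\le6\theta\}}\big).$$

Write $y=|1-h|$. By (4) and (6), every step satisfies
$$m^2\ge M(h):=(y-A\theta^2h)_+^2+\tfrac12\theta^2h^2.$$
It remains to check that $W(h):=M(h)(1-8\theta\mathbf 1_{\{y\le6\theta\}})$ is at least $\exp\ell(h)$. Note that $M(h)\ge y^2-2A\theta^2hy+\theta^2h^2/2$.

- If $y\le\theta/10$, then $W\ge\theta^2/4\ge25y^2$.
- If $\theta/10<y\le1/(8A)$, then $M\ge y^2+\theta^2/8$, and hence $W\ge y^2$.
- If $y>1/(8A)$, then $h/y\le9A\min(h,1)$. Hence
$$W=M\ge y^2\big(1-18A^2\theta^2\min(h,1)\big)\ge y^2\exp\big(-B\theta^2\min(h,1)\big).$$

This proves the lemma. ∎

## 3. One convex function realizes all the states

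Fix $T$. The states compared in this section may come from entirely different stepsize sequences.

### 3.1 Different levels are separated

**Lemma 5.** If $(x,i)$ and $(x',j)$ are states with $i\ne j$, then $\|x-x'\|\ge c\theta(r+r')$.

*Proof.* For unit vectors $u,v$, the vectors $u+v$ and $u-v$ are orthogonal. Hence for $\beta,\beta'\ge0$,
$$\|\beta u+\beta'v\|\ge\tfrac12(\beta+\beta')\|u+v\|. \tag{7}$$
So it suffices to prove $\|\omega-\omega'\|\ge c\theta$. Assume $i<j$.

*Entry directions.* For every entry direction $u$ of a level $k$, there is $\sigma_u$ such that
$$\langle e_{k-1}(\sigma_u),u\rangle\le-\theta/2,\qquad\langle e_{k-1}(\sigma),u\rangle\le\theta/4\quad\text{for }\sigma\le\sigma_u. \tag{8}$$
For $k=1$, take $\sigma_u=0$. Otherwise let $\sigma_u$ be the log-radius before the entering step. That step has $s\ge0.9\theta$, because a jump is critical and a flip has $m\le|a|+\theta h\le1.1h$. Now (8) follows from (2) and (4).

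If $u,\tilde u$ are two entry directions of level $k$, testing against $e_{k-1}(\min(\sigma_u,\sigma_{\tilde u}))$ gives
$$\|u+\tilde u\|\ge\theta/4. \tag{9}$$

*The case $j\ge i+2$.* By (3) and (8), the component of $\omega'$ in $E_{j-1}\oplus E_j$ has squared norm at least $\xi'^2\theta^2/4+1-\xi'^2\ge\theta^2/4$. The vector $\omega$ has no such component.

*The case $j=i+1$.* Let $v$ be the entry direction of $x'$. Since $\langle\omega,\omega'\rangle=\xi'\langle\omega,v\rangle$, we have $\|\omega-\omega'\|\ge\min(\|\omega-v\|,\sqrt2)$. Write $v=\alpha\tilde\omega-s\,e_i(\tilde\rho)$, where $(\tilde x,i)$ is the state before the entering step. We bound $\|\omega-v\|$ in four cases.

1. *The step is a jump.* For some $\sigma$ we have $-\langle e_i(\sigma),v\rangle>T_i(\sigma)+\theta$. By (5), $\|\omega-v\|\ge\theta$.

2. *It is a flip with $|\alpha|\le\frac12$.* By (2), $1\le\alpha^2+s^2$. So $-\langle e_i(\tilde\rho),v\rangle=s+\alpha\tilde\eta\ge0.8$. By (5), $\|\omega-v\|\ge0.3$.

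3. *It is a flip with $|\alpha|>\frac12$, and $\tilde\xi\ge\frac12$.* The component of $\omega-v$ in $E_{<i}$ is $\xi u+|\alpha|\tilde\xi\tilde u$. Its norm is at least $\theta/32$, by (7) and (9).

4. *It is a flip with $|\alpha|>\frac12$, and $\tilde\xi<\frac12$.* Let $\zeta$ be the $E_i$-component of $\tilde\omega$, so that $\frac34\le\|\zeta\|^2\le1$. By (3), both $\zeta$ and the $E_i$-component of $\omega$ are nonpositive functions. Hence
$$\langle\omega-v,\zeta\rangle\ge|\alpha|\,\|\zeta\|^2-s\tilde\eta\ge\tfrac14 .$$

In all cases $\|\omega-v\|\ge c\theta$. ∎

### 3.2 Returning to an old radius

A later state may have a positive component along a direction that an earlier state uses in its gradient. This is the main threat to convexity. The next lemma shows that such a state must also have moved far enough in other directions.

For states $(x,i)$ and $(x',j)$, put
$$d=\|x-x'\|/r,\qquad p=\langle e_i(\rho),x'\rangle/r.$$

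**Lemma 6.** If $i\ne j$, $d\le4\theta$ and $p>13\theta\Gamma$, then
$$d^2\ge p^2+(1+19\Gamma)\theta^2.$$

*Proof.* Fix a sequence of steps leading to $(x',j)$, indexed by $k$. Let $\omega_k$ and $\rho_k$ refer to the state before step $k$.

The $E_i$-component of $x'$ is a combination of the vectors $e_i(\rho_k)$, over the steps taken from level $i$. Since $p>0$, one of these steps has $|\rho_k-\rho|<\Gamma$. In particular $j>i$. Let $k_0$ be the last step taken from level $i$ with $\rho_{k_0}>\rho-\Gamma$. Radii do not increase within a level, so $|\rho_{k_0}-\rho|<\Gamma$.

Define
$$\gamma_k=\alpha_k^{-2}-1\in[0,\infty],\qquad S=\sum_{k>k_0}\gamma_k.$$

**Step 1: it suffices to show $S\ge(1+20\Gamma)\theta^2$.**

Let $Z$ be the closed span of $\{e_i(\sigma):\sigma\le\rho-\Gamma\}$ and of all $E_l$ with $l>i$. Both $x$ and $e_i(\rho)$ are orthogonal to $Z$, and $\langle e_i(\rho),x\rangle\le0$. Hence
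$$d^2\ge p^2+(r'/r)^2\|P_Z\omega'\|^2.$$
By (2), each step $k>k_0$ multiplies the direction by $\alpha_k$ and adds a vector of $Z$. Therefore
$$\|P_{Z^\perp}\omega'\|^2\le\prod_{k>k_0}\alpha_k^2\le\frac1{1+S}.$$
Since $r'/r\ge1-4\theta$, the bound $S\ge(1+20\Gamma)\theta^2$ implies the lemma for small $\theta$.

From now on, suppose for a contradiction that $S<(1+20\Gamma)\theta^2$. Then every product of factors $|\alpha_k|$ over distinct indices $k>k_0$ is at least $\exp(-S/2)\ge\frac12$. For $k>k_0$ put $t_k=s_k/\alpha_k=\theta h_k/a_k$. By (2) and (6),
$$\gamma_k=t_k^2+2t_k\eta_k\ge(1-13\Gamma)t_k^2. \tag{10}$$

**Step 2: exactly one level change follows $k_0$, and it is a very long flip.**

Suppose no level change follows $k_0$. Then step $k_0$ enters level $j=i+1$, and all later steps are stays. By (2), (3) and (4),
$$\langle e_i(\rho),\omega'\rangle=\xi'\big\langle e_i(\rho),\,\alpha_{k_0}\omega_{k_0}-s_{k_0}e_i(\rho_{k_0})\big\rangle\le12\theta\Gamma .$$
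This contradicts $p>13\theta\Gamma$.

A jump has $t_k\ge1/5$, so by (10) no jump follows $k_0$. A flip has $|t_k|=\theta(1+1/|a_k|)/(1+\theta b_k)$, so
$$\gamma_k\ge(1-14\Gamma)\,\theta^2\,(1+1/|a_k|)^2. \tag{11}$$
Thus exactly one flip follows $k_0$. For that flip, $(1+1/|a|)^2\le1+40\Gamma$, and hence $m\ge|a|\ge1/(20\Gamma)$.

**Step 3: $m_{k_0}>1/20$.**

Otherwise $|a_{k_0}|\le1/20$, so $h_{k_0}\ge0.9$ and $s_{k_0}\ge18\theta$. Then $|\langle e_i(\rho_{k_0}),\omega_{k_0+1}\rangle|\ge17\theta$.

Every vector added later is orthogonal to $e_i(\rho_{k_0})$, since it belongs to a higher level or to a log-radius at most $\rho_{k_0}-\log20$. Hence $|\langle e_i(\rho_{k_0}),\omega'\rangle|\ge8\theta$. But (4) gives $|\langle e_i(\rho_{k_0}),\omega\rangle|\le12\theta\Gamma$. This contradicts $d\le4\theta$.

**Step 4: undoing the long flip makes $S$ too large.**

We have $\rho'\le\rho+4\theta\le\rho_{k_0}+1$. By Steps 2 and 3, the stays after $k_0$ have total drop at least $\log\frac1{20\Gamma}-4$. They form at most two runs of consecutive stays. One run, $R$, therefore has total drop
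$$\Delta_R\ge\tfrac12\log\tfrac1{20\Gamma}-2\ge544/\|\varphi\|_1^2.$$
The last inequality holds because $\Gamma$ was chosen small enough.

Let $l<k$ belong to $R$. In the representation (3) of $\omega_k$, the weight of step $l$ is $t_l\prod_{l\le l'<k}\alpha_{l'}\ge t_l/2$. Thus
$$\eta_k\ge\tfrac12\sum_{l\in R,\ l<k}t_l\langle e(\rho_l),e(\rho_k)\rangle.$$
With $Y=\sum_{k\in R}t_k\,e(\rho_k)$, the identity in (10) now gives $\sum_{k\in R}\gamma_k\ge\frac12\|Y\|^2$.

By Lemma 3, $\sum_{k\in R}t_k\ge\theta\Delta_R/2$, so $\int Y\ge\|\varphi\|_1\sqrt\Gamma\,\theta\Delta_R/2$. Also, $Y$ is supported in an interval of length at most $\Delta_R+\Gamma\le2\Delta_R$. By Cauchy–Schwarz,
$$\sum_{k\in R}\gamma_k\ge\tfrac1{16}\|\varphi\|_1^2\,\Gamma\theta^2\Delta_R\ge34\,\Gamma\theta^2.$$
Adding the flip's contribution (11) gives $S\ge(1+20\Gamma)\theta^2$, a contradiction. ∎

### 3.3 The interpolation inequalities

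Attach to each state $(x,i)$ the *datum* $(x,F,G)=(x,f_i(x),\nabla f_i(x))$. Add the datum $(0,0,0)$.

**Lemma 7.** Any two data satisfy
$$Q:=F'-F-\langle G,x'-x\rangle\ge\tfrac\Gamma8\|x-x'\|^2,\qquad\|G-G'\|\le C\|x-x'\|.$$

*Proof.* If the levels agree, or one datum is the origin, both data come from the same $f_i$. The claims then hold because $\theta\nabla\psi_i$ is $\frac1{100}$-Lipschitz.

Now let the levels $i$ and $j$ differ. By (1), (4) and Lemma 5,
$$\|G-G'\|\le\|x-x'\|+2\theta(r+r')\le C\|x-x'\|.$$
Also, (1) gives
$$Q=\tfrac12\|x-x'\|^2-\theta r\langle e_i(\rho),x'\rangle-\theta\eta'r'^2-\theta b\langle x,x'-x\rangle .$$
By (4), it follows that
$$Q/r^2\ge\tfrac12d^2-\theta p-\mathcal E,\qquad \mathcal E=6\Gamma\theta^2(1+d)^2+A\theta^2d.$$
Lemma 5 gives $\theta\le Cd$, so $\mathcal E\le C(\Gamma+\theta)d^2\le d^2/8$. Moreover $p\le d$, because $\langle e_i(\rho),x\rangle\le0$.

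If $d>4\theta$ or $p\le13\theta\Gamma$, then $\theta p\le d^2/4$, and hence $Q/r^2\ge d^2/8$.

Otherwise Lemma 6 applies, and $\mathcal E\le7\Gamma\theta^2$. Therefore
$$Q/r^2\ge\tfrac12(p-\theta)^2+\tfrac{19}2\Gamma\theta^2-7\Gamma\theta^2\ge2\Gamma\theta^2\ge\tfrac\Gamma8d^2 .\qquad∎$$

### 3.4 Proof of Proposition 2

Put $\mu=\Gamma/8$, and for each datum set $\hat F=F-\frac\mu2\|x\|^2$ and $\hat G=G-\mu x$. By Lemma 7 there is $K\ge100$, independent of $T$, such that any two data satisfy
$$\hat F'-\hat F-\langle\hat G,x'-x\rangle\ge\tfrac1{2K}\|\hat G-\hat G'\|^2. \tag{12}$$
Taking the supremum over all data, define
$$\Phi_T(g)=\sup\Big\{\langle x,g\rangle-\hat F+\tfrac1{2K}\|g-\hat G\|^2\Big\}.$$
The function $\Phi_T-\|\cdot\|^2/(2K)$ is a supremum of affine functions, so $\Phi_T$ is $(1/K)$-strongly convex. Since $\hat F\ge\|x\|^2/3$ and $\|\hat G\|\le2\|x\|$, we have $0\le\Phi_T(g)\le2\|g\|^2$. Hence $\Phi_T$ is continuous, and its conjugate $\Phi_T^*$ is convex and $K$-smooth.

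For each datum, $\Phi_T(g)\ge\langle x,g\rangle-\hat F$ for all $g$. By (12), equality holds at $g=\hat G$. Therefore $\Phi_T^*(x)=\hat F$ and $\nabla\Phi_T^*(x)=\hat G$. It follows that
$$f_T=\Phi_T^*+\tfrac\mu2\|\cdot\|^2$$
is $\mu$-strongly convex, is $\Lambda$-smooth with $\Lambda=K+\mu$, and matches every datum.

We check measurability in $T$. A finite list of stepsizes and step types determines a datum. That list is realized exactly when $T$ satisfies finitely many strict inequalities, which define an open set in the product topology. So $T\mapsto\Phi_T(g)$ is lower semicontinuous. The supremum defining $\Phi_T^*(x)$ can be restricted to a countable dense set of $g$. Thus $f_T(x)$ is measurable in $T$, and so is $\nabla f_T(x)$, by difference quotients and separability.

For any stepsizes, (GD) on $f_T$ coincides with the process of Section 2 as long as that process has not been killed. Lemma 4 now gives the proposition. ∎

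## 4. Proof of Theorem 1

### 4.1 Averaging over curvatures

**Lemma 8.** Fix $\theta$ sufficiently small. There are $q\in(\frac12,\frac34]$ and $C$ with the following property. For $0<\epsilon\le\frac12$, let $\nu$ be the probability measure on $[\epsilon,1]$ with density proportional to $\lambda^{-1-q}$. Then
$$\int\ell(\lambda h)\,d\nu(\lambda)\ge-C\epsilon^q\qquad\text{for all }h\ge0.$$

*Proof.* Differentiation verifies that
$$J(v):=\int_v^\infty\log|1-u|\,u^{-3/2}\,du=\frac{2\log|1-v|}{\sqrt v}+2\log\frac{1+\sqrt v}{|1-\sqrt v|},$$
where the right side extends continuously to $v=0$ and $v=1$. The function $J$ vanishes at $0$ and at infinity. It increases strictly on $[0,2]$ and decreases strictly afterwards. So $J>0$ on $(0,\infty)$.

For small $\theta$ and all $v\in[0,3]$, it follows that
$$\int_v^\infty\ell(u)u^{-3/2}\,du\ge2J(v)+\frac\theta{10}\mathbf 1_{\{v\le1/2\}}-4B\theta^2\ge\frac\theta{20}.$$
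The function $\ell$ is $O(u)$ at $0$, and logarithmic at $1$ and at infinity. By dominated convergence,
$$\int_0^\infty|\ell(u)|\,|u^{-1-q}-u^{-3/2}|\,du\to0\qquad\text{as }q\downarrow\tfrac12 .$$
We may therefore fix $q\in(\frac12,\frac34]$ such that
$$\int_v^\infty\ell(u)u^{-1-q}\,du\ge\frac{\theta}{40}\qquad\text{for }0\le v\le3.$$

Let $I(h)=\int_\epsilon^1\ell(\lambda h)\lambda^{-1-q}\,d\lambda$. Clearly $I(0)=0$. If $\epsilon h>3$, the integrand is nonnegative. If $0<\epsilon h\le3$, we use $\ell(u)\le1+2\log(1+u)$ to get
$$I(h)=h^q\int_{\epsilon h}^\infty\frac{\ell(u)}{u^{1+q}}\,du-\int_1^\infty\frac{\ell(\lambda h)}{\lambda^{1+q}}\,d\lambda\ \ge\ \frac\theta{40}h^q-C\big(1+\log(1+h)\big).$$
The right side is bounded below, uniformly in $h$ and $\epsilon$. Dividing by $\int_\epsilon^1\lambda^{-1-q}\,d\lambda\ge\epsilon^{-q}/4$ proves the lemma. ∎

From now on $\theta$ and $q$ are fixed, so all constants are absolute. Set $\delta=q-\frac12$, and note that $1/q<2-\delta$.

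### 4.2 Part (a)

Let $\kappa\ge\kappa_0:=2\Lambda/\mu$ and $\epsilon=\Lambda/(\mu\kappa)$. The Hilbert space $\mathcal H=L^2(\mathbb P\otimes\nu;H)$ is separable and infinite-dimensional, hence isometric to $\ell^2$. Define on it
$$f(X)=\iint\frac\lambda\Lambda\,f_T\big(X(T,\lambda)\big)\,d\mathbb P(T)\,d\nu(\lambda).$$
Integrating the upper and lower quadratic bounds for $f_T$ shows that $f$ is $1$-smooth and $(1/\kappa)$-strongly convex, with
$$\nabla f(X)(T,\lambda)=\frac\lambda\Lambda\nabla f_T\big(X(T,\lambda)\big).$$
Its minimizer is $0$, and $f(0)=0$. Start at the constant function $X_0\equiv x_0$, which has norm one. Neither $f$ nor $X_0$ depends on any stepsizes.

Now take any nonnegative sequence $(h_k)$. In the fibre $(T,\lambda)$, the iteration is (GD) on $f_T$ with stepsizes $\lambda h_k/\Lambda$. These numbers are the same for all $T$. Proposition 2, Jensen's inequality and Lemma 8 give
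$$\|X_n\|^2\ge\int\exp\Big(\sum_{k<n}\ell(\lambda h_k/\Lambda)\Big)d\nu\ge\exp\Big(\sum_{k<n}\int\ell(\lambda h_k/\Lambda)\,d\nu\Big)\ge\exp(-Cn\epsilon^q).$$
Since $\epsilon$ is a constant multiple of $1/\kappa$, this proves (a).

### 4.3 Part (b)

For $i\ge0$, let $f^{(i)}$ and the unit vector $X_0^{(i)}$ be given by (a) with $\kappa_i=\kappa_02^{i/q}$. Put $\beta_i=1/(i+1)$. On the Hilbert direct sum of their spaces, define
$$f(x)=\sum_{i\ge0}\beta_i^2\,f^{(i)}\big(x^{(i)}/\beta_i\big),\qquad x_0=\big(\beta_iX_0^{(i)}\big)_{i\ge0}.$$
This function is convex and $1$-smooth, with minimum $f(0)=0$, and $\|x_0\|^2=\pi^2/6$. The iteration acts on each summand separately.

Given $n\ge1$, take $i=\lceil\log_2n\rceil$. By (a), $\|x_n^{(i)}\|\ge c\beta_i$. Strong convexity of the $i$th summand gives
$$f(x_n)\ge c\beta_i^2/\kappa_i,\qquad\|\nabla f(x_n)\|\ge c\beta_i/\kappa_i .$$
Both are at least $c\,n^{-1/q}/\log^2(n+1)$. Since $1/q<2-\delta$, this proves (b).

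### 4.4 Part (c)

Fix $N$ and $\kappa$, and let $f,X_0$ be as in Section 4.2. We handle large stepsizes with a quadratic, and bounded stepsizes by approximating $f$.

Choose distinct $\lambda_0,\dots,\lambda_N\in[1/\kappa,1]$. Run (GD) on $f_{\rm quad}(y)=\frac12\sum_i\lambda_i(y^{(i)})^2$ from $y_0=(1,\dots,1)/\sqrt{N+1}$. For $n\le N$,
$$\|y_n\|^2=\frac1{N+1}\sum_iP(\lambda_i)^2,\qquad P(\lambda)=\prod_{k<n}(1-h_k\lambda).$$
This expression is the square of a norm on polynomials of degree at most $N$, and $|P'(0)|=\sum_{k<n}h_k$. So there is $R<\infty$ such that $\|y_n\|\ge1$ whenever $\sum_{k<n}h_k\ge R$.

Let $\Pi_d$ be the orthogonal projections onto increasing finite-dimensional subspaces $V_d\ni X_0$ whose union is dense in $\mathcal H$. Let $X_k^d$ be the iterates for $f|_{V_d}$. If $\sum_{k<n}h_k\le R$, then for $k<n$,
$$\|X^d_{k+1}-X_{k+1}\|\le(1+R)\|X^d_k-X_k\|+R\,\|(I-\Pi_d)\nabla f(X_k)\|.$$
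As the stepsizes range over this compact set, the vectors $\nabla f(X_k)$ range over a compact subset of $\mathcal H$. The last term therefore tends to zero uniformly as $d\to\infty$. For large $d$, all such stepsizes and all $n\le N$, we obtain
$$\|X_n^d\|\ge2^{-1/2}\exp(-Cn\kappa^{-q}).$$

Now take the function $f(X)+f_{\rm quad}(y)$ on $V_d\oplus\mathbb R^{N+1}$, started at $(X_0,y_0)$, which has norm $\sqrt2$. It satisfies the first claim of (c). For the second claim, take $\kappa=\kappa_0N^{1/q}$ and use that the objective gap at $x_n$ is at least $\|x_n\|^2/(2\kappa)$. ∎

## References

[1] J. Y. Bello Cruz, T. T. A. Nghia. On the convergence of the forward-backward splitting method with linesearches. *Optim. Methods Softw.* 31 (2016).

[2] Y. Nesterov. A method of solving a convex programming problem with convergence rate $O(1/k^2)$. *Dokl. Akad. Nauk SSSR* 269 (1983).

[3] A. Beck, M. Teboulle. A fast iterative shrinkage-thresholding algorithm for linear inverse problems. *SIAM J. Imaging Sci.* 2 (2009).

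[4] D. Young. On Richardson's method for solving linear systems with positive definite matrices. *J. Math. and Phys.* 32 (1953).

[5] A. Nemirovski, D. Yudin. *Problem Complexity and Method Efficiency in Optimization.* Wiley, 1983.

[6] J. M. Altschuler, P. A. Parrilo. Acceleration by stepsize hedging: Silver stepsize schedule for smooth convex optimization. *Math. Program.* (2025).

[7] B. Grimmer, K. Shu, A. L. Wang. Accelerated gradient descent via long steps. Preprint, 2023.

[8] J. Bok, J. M. Altschuler. Accelerating proximal gradient descent via silver stepsizes. *COLT*, 2025.

[9] J. Ma, Y. Chen. A lower bound for stepsize-based acceleration of gradient descent. arXiv:2608.10418.

[10] M. Jung, H. Cho, C. Yun. Stronger lower bounds for (non-)anytime acceleration of gradient descent. arXiv:2609.04032.

[11] Y. Ye, K. Liu. Silver rate is (almost) optimal for gradient descent. arXiv:2609.09152. For the strongly convex case, see K. Liu, Y. Ye, arXiv:2609.26873.

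[12] Y. Jeong, Y. Hong. Silver rate is sharp for gradient descent. arXiv:2611.30100.

[13] E. de Klerk, F. Glineur, A. B. Taylor. On the worst-case complexity of the gradient method with exact line search for smooth strongly convex functions. arXiv:1606.09365.

[14] J. M. Altschuler, P. A. Parrilo. Acceleration by random stepsizes: Hedging, equalization, and the arcsine stepsize schedule. arXiv:2412.05790.

[15] A. B. Taylor, J. M. Hendrickx, F. Glineur. Smooth strongly convex interpolation and exact worst-case performance of first-order methods. *Math. Program.* 161 (2017).
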